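\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{Proof}[1][Proof]{\par\medskip\noindent{\bf #1.\ }}{\hfill$\square$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sg}{\sigma}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\title{\sf Monotonicity of a transportation distance and Brownian motion along mean curvature flow through singularities}
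\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Brownian motion along the level set flow of an arbitrary compact subset of $\R^{n+1}$. Its transition probabilities are H\"older continuous in the Wasserstein distance, also at singular points, with a constant depending only on $n$. It is unique whenever the singular set is small, for instance for mean convex flows. The proof rests on a time-dependent transportation distance which is monotone along heat distributions. As a corollary, every point reached at the first singular time of an embedded flow carries exactly one conjugate heat kernel. We also show that the Choi--Wang eigenvalue bound for embedded minimal hypersurfaces comes from a Wasserstein estimate which is uniform in area, curvature and topology.
\end{abstract}

\noindent\textbf{Keywords:} mean curvature flow, level set flow, Brownian motion, transportation cost, monotonicity formula, minimal hypersurface

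\noindent\textbf{Mathematics Subject Classification (2020):} 53E10, 58J65, 35K10, 53C42, 60J60

\section{Introduction}

A lower Ricci curvature bound is equivalent to a contraction of heat distributions in the Wasserstein distance \cite{RS}, and super Ricci flows are characterized in the same way \cite{MT}. Such estimates involve no bound on the full curvature tensor. They therefore survive the formation of singularities, and they are a starting point of Bamler's theory of singular limits of Ricci flows \cite{Bam}.

For mean curvature flow this mechanism is absent. The induced metrics satisfy
\[
\partial_t g+2\Ric=-2A^2,
\]
where $A$ is the second fundamental form. The right hand side has the wrong sign and is unbounded near a singularity. This raises the following problem. Does Brownian motion along the flow have a well-defined law when it starts at a singular point? Can it be defined along the weak flow for all times, depending continuously on its starting point? We answer both questions affirmatively for embedded flows of hypersurfaces.

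Let $(M_t)_{t\in[0,T)}$ be a smooth mean curvature flow of closed hypersurfaces. Write $D_t$ for the time derivative along normal trajectories. For $s\le t$ and $x\in M_t$, the \emph{conjugate heat kernel} $\nu_{x,t;s}$ is the probability measure on $M_s$ such that
\[
u(x,t)=\int u(\cdot,s)\,d\nu_{x,t;s}
\]
for every solution of $D_tu=\Delta_{M_t}u$. Let $W_1$ be the $L^1$-Wasserstein distance associated with the distance of the \emph{ambient} space. For smooth flows our estimate reads as follows.

\begin{Thm}\label{th:smooth}
For each $n\ge1$ there is a constant $C=C(n)$ with the following property. For every smooth mean curvature flow of closed embedded hypersurfaces in $\R^{n+1}$, all $s\le t$ and all $x,y\in M_t$,
\begin{equation}\label{eq:smooth}
W_1(\nu_{x,t;s},\nu_{y,t;s})\le C\left(|x-y|+(t-s)^{1/4}|x-y|^{1/2}\right).
\end{equation}
\end{Thm}

The constant does not depend on curvature, area, entropy or topology. The points $x$ and $y$ may be far apart within $M_t$, or lie on different components. Both hypotheses on $M_t$ are needed. The two preimages of a transversal double point of an immersion have different kernels. In codimension two, one can move two intersecting spheres into parallel hyperplanes at an arbitrarily small distance.

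The full statement, Theorem~\ref{th:exist}, concerns the level set flow of any compact set. Before turning to it we record what happens at the first singular time. Let $M_T$ be the set of limits of sequences $x_i\in M_{t_i}$ with $t_i\uparrow T<\infty$. An \emph{entrance law} is a family of probability measures $\mu_s$ on $M_s$, $0\le s<T$, such that $\mu_s=\int\nu_{y,t;s}\,\mu_t(dy)$ for $s\le t<T$.

\begin{Cor}\label{cor:entrance}
In the setting of Theorem~\ref{th:smooth}, for $x\in M_T$ and $s<T$ the limit
\[
\nu_{x,T;s}:=\lim_{i\to\infty}\nu_{x_i,t_i;s}
\]
exists and is the same for all sequences $(x_i,t_i)\to(x,T)$ with $x_i\in M_{t_i}$ and $t_i<T$. The map $\mu\mapsto\left(\int\nu_{x,T;s}\,\mu(dx)\right)_{s<T}$ is a bijection from the probability measures on $M_T$ onto the entrance laws.
\end{Cor}

Let us describe what was known. The closest result is due to Coulibaly-Pasquier \cite{CP}. For a strictly convex hypersurface he constructed a Brownian motion starting at the extinction time and proved that its law is unique. He used Huisken's convergence theorem and the Kendall--Cranston coupling. Corollary~\ref{cor:entrance} removes convexity and assumes nothing about the type or the multiplicity of the singularity.

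Beyond the singular time, Soner and Touzi \cite{ST} and Buckdahn, Cardaliaguet and Quincampoix \cite{BCQ} represented the level set flow by controlled martingales. These representations do not give transition probabilities that are continuous in the starting point. We know of no earlier construction with this property, nor of a printed conjecture about it. For minimal surfaces in $\R^3$, Neel \cite{Neel} coupled Brownian motions so that their ambient distance is dominated by a time-changed two-dimensional Bessel process. Colding and Minicozzi \cite{CM} proved H\"older estimates for harmonic functions on minimal disks under an area bound.

Our argument does not work on the hypersurface itself. Embeddedness lets us regard the heat equation on $M_t$ as the restriction of a degenerate parabolic equation on the ambient space. Its coefficients lie exactly on the boundary of the class studied by Cordes \cite{Cor} and Talenti \cite{Tal}, where their estimate for the Hessian is lost. We combine their algebraic inequality with Huisken's weight \cite{Hui} and obtain a monotonicity formula for the Dirichlet energy. The formula resembles Ilmanen's formula for the Allen--Cahn equation \cite{Ilm}. The idea of applying Bochner's formula to an ambient extension goes back to Choi and Wang \cite{CW}, and the same method strengthens their theorem.

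\begin{Cor}\label{cor:sphere}
Let $\Sigma$ be a closed embedded minimal hypersurface of the unit sphere $\mathbb{S}^{n+1}$, with heat distributions $p_t(x,\cdot)$. Then, for $x,y\in\Sigma$ and $t\ge0$,
\[
W_1(p_t(x,\cdot),p_t(y,\cdot))\le C(n)\,\e^{-nt/2}\,d_{\mathbb{S}^{n+1}}(x,y)^{1/2}.
\]
\end{Cor}

This is a special case of Theorem~\ref{th:minimal}. It contains the bound $\lambda_1(\Sigma)\ge n/2$ of \cite{CW}, but it does not improve that number. Yau's conjecture $\lambda_1(\Sigma)=n$ is not settled here; see \cite{DSS,Zhao} for recent work on it. We also do not know whether the exponent $1/2$ in \eqref{eq:smooth} is optimal, or whether our Brownian motion is unique when the singular set is large.

Section~\ref{sec:main} contains the definitions and the main theorems. The monotonicity formula is proved in section~\ref{sec:mono}. In section~\ref{sec:dist} we compare our distance with ordinary transportation costs. Brownian motion is constructed in section~\ref{sec:constr}, and section~\ref{sec:unique} deals with its uniqueness and with smooth flows. Section~\ref{sec:minimal} treats minimal hypersurfaces, including a compactness theorem for their heat semigroups.

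\section{Framework and the main result}\label{sec:main}

Put $m=n+1$. Let $\Gamma_0\subset\R^m$ be compact. Choose a smooth function $\ph_0\ge0$ whose zero set is $\Gamma_0$ and which equals $1$ outside a ball. For $\ep\in(0,1)$ consider
\begin{equation}\label{eq:ES}
\partial_t\ph^\ep=a^\ep:\nabla^2\ph^\ep,\qquad
a^\ep:=I-\frac{\nabla\ph^\ep\otimes\nabla\ph^\ep}{|\nabla\ph^\ep|^2+\ep^2},\qquad
\ph^\ep(\cdot,0)=\ph_0,
\end{equation}
where $a:b=\tr(ab)$. We use the following results of Evans and Spruck \cite[Sections 4--6]{ES}; see also \cite{CGG}.
\begin{itemize}
\item The problem \eqref{eq:ES} has a bounded smooth solution with bounded gradient.
\item As $\ep\to0$, $\ph^\ep$ converges locally uniformly to a continuous function $\ph$. The compact sets $\Gamma_t=\{\ph(\cdot,t)=0\}$ do not depend on $\ph_0$. They form the \emph{level set flow} of $\Gamma_0$.
\item If $\Gamma_0$ is a smooth closed embedded hypersurface, then $\Gamma_t$ agrees with the classical flow as long as the latter exists.
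\end{itemize}
For fixed $\ep$ the equation \eqref{eq:ES} is uniformly parabolic. Hence all derivatives of $\ph^\ep$ are bounded on each strip $\R^m\times[0,T]$ by the standard estimates \cite{LSU}.

Let $\cM=\{(x,t):x\in\Gamma_t\}$. A point of $\cM$ with $t>0$ is \emph{regular} if, in a neighborhood of it, $\cM$ is the track of a smooth embedded mean curvature flow. The other points with $t>0$ form the \emph{singular set} $\cS$.

We introduce the compact convex set of symmetric matrices
\[
\cA:=\{a:\ I-a\ge0,\ \tr(I-a)\le1\}.
\]
It contains the orthogonal projections onto hyperplanes and the matrices $a^\ep$. Every $a\in\cA$ satisfies
\begin{equation}\label{eq:A}
0\le a\le I,\qquad \tr a\ge n,\qquad |I-a|\le1,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm.

Our processes run backward in the time of the flow. Let $X(\tau)$ be the coordinate process on $C([0,\infty);\R^m)$. Under the law $\P_{x,t}$ below, $X(\tau)$ is the position at time $t-\tau$, and $X$ is constant for $\tau\ge t$. We denote the law of $X(t-s)$ by $\nu_{x,t;s}$.

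\begin{Defn}\label{def:BM}
A \emph{Brownian motion along $(\Gamma_t)$} is a family of laws $(\P_{x,t})_{(x,t)\in\cM}$ with the following properties.
\begin{enumerate}
\item[(B1)] Almost surely $X(0)=x$ and $X(\tau)\in\Gamma_{t-\tau}$ for all $\tau\in[0,t]$.
\item[(B2)] $X$ is a martingale. On $[0,t]$ its quadratic variation is $2\int_0^\tau a(r)\,dr$, where $a(r)\in\cA$ for almost every $r$.
\item[(B3)] Given the past up to $\tau\le t$, the law of $X(\tau+\cdot)$ is $\P_{X(\tau),t-\tau}$.
\item[(B4)] For each $s$, the map $(x,t)\mapsto\nu_{x,t;s}$ is weakly continuous on $\cM\cap\{t\ge s\}$.
\end{enumerate}
\end{Defn}

Lemma~\ref{lem:regular} justifies the name. On the regular part such a process is the diffusion generated by $\Delta_{\Gamma_t}-D_t$, and $\int F\,d\nu_{x,t;s}$ solves the heat equation there.

\begin{Thm}\label{th:exist}
For every compact $\Gamma_0\subset\R^{n+1}$ there is a Brownian motion along $(\Gamma_t)$ such that
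\begin{equation}\label{eq:holder}
W_1(\nu_{x,t;s},\nu_{y,t';s})\le C(n)\left(\delta+(t-s)^{1/4}\delta^{1/2}\right),\qquad
\delta:=|x-y|+\sqrt{t-t'},
\end{equation}
for all $(x,t),(y,t')\in\cM$ and $0\le s\le t'\le t$.
\end{Thm}

Behind \eqref{eq:holder} lies an exact monotonicity. Let $G_\sg(x)=(4\pi\sg)^{-m/2}\e^{-|x|^2/4\sg}$. Let $C_b^\infty$ be the space of smooth functions on $\R^m$ which are bounded together with all their derivatives. For $\theta>0$ and $F\in C_b^\infty$ set
\[
[F]_\theta^2:=\sup_{z\in\R^m,\ 0<\sg\le\theta}\ \sqrt{\sg}\int_{\R^m}|\nabla F(x)|^2\,G_\sg(x-z)\,dx.
\]
In analogy with the Kantorovich--Rubinstein formula, we define
\[
\cD_\theta(\mu,\mu'):=\sup\left\{\int F\,d(\mu-\mu'):\ F\in C_b^\infty,\ [F]_\theta\le1\right\}
\]
for probability measures $\mu,\mu'$ with finite first moment.

\begin{Thm}\label{th:mono}
The Brownian motion in Theorem~\ref{th:exist} can be chosen so that the following also holds. Let $\mu^{(1)},\mu^{(2)}$ be probability measures on $\Gamma_t$, and put $\mu^{(i)}_s=\int\nu_{x,t;s}\,\mu^{(i)}(dx)$. Then, for $0\le s_1\le s_2\le t<T$,
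\[
\cD_{T-s_1}(\mu^{(1)}_{s_1},\mu^{(2)}_{s_1})\le\cD_{T-s_2}(\mu^{(1)}_{s_2},\mu^{(2)}_{s_2}).
\]
\end{Thm}

Let $\mathcal{H}^n_{\mathrm{par}}$ be the $n$-dimensional Hausdorff measure for the parabolic distance $\max(|x-y|,|t-s|^{1/2})$. In this normalization the track of a smooth flow has dimension $n+2$.

\begin{Thm}\label{th:unique}
If $\mathcal{H}^n_{\mathrm{par}}(\cS)=0$, then there is exactly one Brownian motion along $(\Gamma_t)$.
\end{Thm}

\begin{Rem}
White \cite{Wh} proved that $\cS$ has parabolic Hausdorff dimension at most $n-1$ when $\Gamma_0$ bounds a compact strictly mean convex domain. Thus every such flow carries a canonical heat flow through all its singularities.
\end{Rem}

\section{A monotonicity formula}\label{sec:mono}

In this section $(N,g)$ is either $\R^m$ or a closed $m$-dimensional Riemannian manifold. We call $a$ a \emph{smooth admissible coefficient} if it is a smooth time-dependent field of symmetric endomorphisms of $TN$ with the following properties. It takes values in $\cA$, and on bounded time intervals it is uniformly positive definite and has bounded derivatives of all orders. For such $a$ and for initial data in $C_b^\infty$ (or $C^\infty(N)$), the equation
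\begin{equation}\label{eq:lin}
\partial_tU=a:\nabla^2U
\end{equation}
has a unique solution whose derivatives are all bounded on bounded time intervals \cite{LSU}. None of the estimates below depends on the smoothness or on the ellipticity constant of $a$.

For a positive smooth function $\eta$ on space-time, define the quadratic form
\[
\mathcal{Q}_\eta:=(\partial_t\eta+\Delta\eta)\,g-\eta\,\nabla^2\log\eta.
\]

\begin{Prop}\label{prop:formula}
Let $U$ solve \eqref{eq:lin}. If $N=\R^m$, assume that $\eta$ is a Gaussian function of $x$ at each time. Then
\begin{align}\label{eq:formula}
\frac{d}{dt}\int\eta|\nabla U|^2
&=\int\mathcal{Q}_\eta(\nabla U,\nabla U)-\int\eta\Ric(\nabla U,\nabla U)\nonumber\\
&\quad-\int\eta\left(\partial_tU+\langle\nabla\log\eta,\nabla U\rangle\right)^2\nonumber\\
&\quad-\int\eta\left(|\nabla^2U|^2-\left((I-a):\nabla^2U\right)^2\right),
\end{align}
and the last two integrands are nonnegative.
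\end{Prop}

\begin{Proof}
Write $V=\nabla U$ and consider the vector field
\[
Y:=\nabla_VV-(\Delta U)V=\dv\left(|V|^2g-V\otimes V\right).
\]
Bochner's formula gives $\dv Y=|\nabla^2U|^2+\Ric(V,V)-(\Delta U)^2$. We multiply by $\eta$ and integrate by parts twice to obtain
\begin{equation}\label{eq:bochner}
0=\int\left(|V|^2\Delta\eta-\nabla^2\eta(V,V)\right)+\int\eta\left((\Delta U)^2-|\nabla^2U|^2-\Ric(V,V)\right).
\end{equation}
Put $v=\partial_tU$, $q=(I-a):\nabla^2U$ and $b=\langle\nabla\log\eta,V\rangle$. Then $\Delta U=v+q$ by \eqref{eq:lin}. One integration by parts yields
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\int\eta|V|^2=\int|V|^2\partial_t\eta-2\int\eta\,v\,(v+q+b).
\end{equation}
We add \eqref{eq:bochner} to \eqref{eq:deriv} and use
\[
(v+q)^2-2v(v+q+b)=-(v+b)^2+q^2+b^2.
\]
Since $\nabla^2\eta(V,V)-\eta b^2=\eta\,\nabla^2\log\eta(V,V)$, the sum is \eqref{eq:formula}. Finally $|q|\le|I-a|\,|\nabla^2U|\le|\nabla^2U|$ by \eqref{eq:A}.
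\end{Proof}

\begin{Cor}\label{cor:seminorm}
Let $N=\R^m$ and let $U$ solve \eqref{eq:lin} on $[s_1,s_2]$. Then, for $T>s_2$,
\[
[U(\cdot,s_2)]_{T-s_2}\le[U(\cdot,s_1)]_{T-s_1}.
\]
\end{Cor}

\begin{Proof}
Fix $z\in\R^m$ and $0<\sg_0\le T-s_2$. Put $\sg=\sg_0+s_2-t$ and $\eta(x,t)=\sqrt{\sg}\,G_\sg(x-z)$. Then
\[
\partial_t\eta+\Delta\eta=-\frac{\eta}{2\sg},\qquad\nabla^2\log\eta=-\frac{g}{2\sg},
\]
so that $\mathcal{Q}_\eta=0$. By Proposition~\ref{prop:formula}, $\int\eta|\nabla U|^2$ is nonincreasing in $t$. At $t=s_1$ we have $\sg\le T-s_1$, so its value there is at most $[U(\cdot,s_1)]^2_{T-s_1}$. It remains to take the supremum over $z$ and $\sg_0$.
\end{Proof}

\section{Properties of the distance}\label{sec:dist}

Until section~\ref{sec:minimal}, $C$ denotes constants depending only on $n$. We use Morrey's lemma in the following form \cite[Theorem 7.19]{GT}. If $\int_{B_r}|\nabla F|\le\Lambda r^{m-1/2}$ for all balls $B_r$ contained in a domain, then the oscillation of $F$ on each such ball is at most $C\Lambda r^{1/2}$.

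\begin{Lem}\label{lem:compare}
Put $c_\theta(r)=r^{1/2}+\theta^{-1/4}r$. For $F\in C_b^\infty$ and $x,y\in\R^m$,
\begin{equation}\label{eq:compare}
[F]_\theta\le\theta^{1/4}\Lip(F),\qquad|F(x)-F(y)|\le C\,[F]_\theta\,c_\theta(|x-y|).
\end{equation}
Consequently
\[
\theta^{-1/4}W_1(\mu,\mu')\le\cD_\theta(\mu,\mu')\le C\inf_\pi\int c_\theta(|x-y|)\,\pi(dx\,dy),
\]
where $\pi$ runs over the couplings of $\mu$ and $\mu'$.
\end{Lem}

\begin{Proof}
The first inequality in \eqref{eq:compare} holds because $G_\sg$ is a probability density.

For $r\le\sqrt\theta$, the choice $\sg=r^2$ in the definition of $[F]_\theta$ gives
\[
\int_{B_r(z)}|\nabla F|^2\le C\,[F]_\theta^2\,r^{m-1}.
\]
By the Cauchy--Schwarz inequality and Morrey's lemma, $|F(x)-F(y)|\le C[F]_\theta|x-y|^{1/2}$ whenever $|x-y|\le\sqrt\theta$. If $|x-y|>\sqrt\theta$, we divide the segment from $x$ to $y$ into at most $2|x-y|/\sqrt\theta$ pieces of length at most $\sqrt\theta$. This proves \eqref{eq:compare}.

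The upper bound for $\cD_\theta$ follows by integration against $\pi$. The lower bound follows from the Kantorovich--Rubinstein formula, in which it suffices to use $1$-Lipschitz functions in $C_b^\infty$.
\end{Proof}

Let $a$ be a smooth admissible coefficient on $\R^m$. Let $\P^a_{x,t}$ be the law of the solution of
\[
dX(\tau)=\sqrt{2a(X(\tau),t-\tau)}\,dB(\tau),\qquad X(0)=x,
\]
stopped at $\tau=t$. Denote the law of $X(t-s)$ by $\nu^a_{x,t;s}$. By It\^o's formula,
\[
P^a_{s,t}F(x):=\int F\,d\nu^a_{x,t;s}
\]
is the solution of \eqref{eq:lin} which equals $F$ at time $s$. Since $0\le a\le I$, we have
\begin{equation}\label{eq:moments}
\E|X(\tau)-X(\tau')|^2\le2m|\tau-\tau'|,\qquad\E|X(\tau)-X(\tau')|^4\le C|\tau-\tau'|^2.
\end{equation}

\begin{Prop}\label{prop:approx}
The kernels $\nu^a$ satisfy \eqref{eq:holder} for all $x,y\in\R^m$. Moreover
\[
W_1(\nu^a_{x,t;s},\nu^a_{x,t;s'})\le\sqrt{2m|s-s'|}.
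\]
\end{Prop}

\begin{Proof}
The second assertion follows from \eqref{eq:moments}.

For the first, take $F\in C_b^\infty$ with $\Lip(F)\le1$, and put $U(\cdot,r)=P^a_{s,r}F$ and $\theta=t'-s$. If $\theta>0$, then Corollary~\ref{cor:seminorm} with $T=t'+\theta$ gives
\[
[U(\cdot,t')]_\theta\le[F]_{2\theta}\le(2\theta)^{1/4}.
\]
By Lemma~\ref{lem:compare}, for all $w\in\R^m$,
\[
|U(w,t')-U(y,t')|\le C\left(|w-y|+\theta^{1/4}|w-y|^{1/2}\right).
\]
This is also true when $\theta=0$. Now $U(x,t)=\E^a_{x,t}[U(X(t-t'),t')]$, and $\E^a_{x,t}|X(t-t')-y|\le C\delta$ by \eqref{eq:moments}. Jensen's inequality therefore gives
\[
|U(x,t)-U(y,t')|\le C\left(\delta+\theta^{1/4}\delta^{1/2}\right).
\]
We conclude by taking the supremum over $F$.
\end{Proof}

\section{Construction of the Brownian motion}\label{sec:constr}

\begin{Proof}[Proof of Theorem~\ref{th:exist}]
The field $a^\ep$ in \eqref{eq:ES} is a smooth admissible coefficient. We write $\P^\ep$, $\nu^\ep$ and $P^\ep$ for the associated objects.

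\smallskip
\emph{Convergence of the kernels.}
By Proposition~\ref{prop:approx}, the maps $(x,t,s)\mapsto\nu^\ep_{x,t;s}$ are locally equicontinuous with respect to $W_1$. By \eqref{eq:moments} their values have locally uniformly bounded second moments. Hence, on compact sets of parameters, the values lie in a $W_1$-compact set. The Arzel\`a--Ascoli theorem gives a sequence $\ep\to0$ along which $\nu^\ep_{x,t;s}$ converges in $W_1$, locally uniformly in $(x,t,s)$. We keep this sequence from now on and call the limit $\nu_{x,t;s}$. It satisfies \eqref{eq:holder}, and hence (B4). Put $P_{s,t}F(x)=\int F\,d\nu_{x,t;s}$.

\smallskip
\emph{Convergence of the processes and (B3).}
Suppose that continuous functions $F^\ep$ converge to $F$ boundedly and locally uniformly. By \eqref{eq:moments}, $P^\ep_{s,t}F^\ep$ then converges to $P_{s,t}F$ in the same sense. Iterating this remark, we see that $P_{s,t}=P_{r,t}P_{s,r}$ for $s\le r\le t$. We also see that the finite-dimensional distributions of $\P^\ep_{x,t}$ converge to those of the Markov process with transition kernels $\nu$.

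The laws $\P^\ep_{x,t}$ are tight by \eqref{eq:moments} and Kolmogorov's criterion. Thus, for every $(x,t)$, they converge weakly to a law $\P_{x,t}$, and these laws satisfy (B3).

\smallskip
\emph{Proof of (B2).}
For a symmetric matrix $\Xi$ put $h(\Xi)=\max_{a\in\cA}\Xi:a$. Under $\P^\ep_{x,t}$ the process $X$ is a martingale, and
\[
\langle\Xi X(\tau),X(\tau)\rangle-2\tau h(\Xi),\qquad0\le\tau\le t,
\]
is a supermartingale. Both properties pass to the limit, because of the uniform bound on fourth moments.

By the uniqueness of the Doob--Meyer decomposition, the matrix $\langle X\rangle$ of quadratic variations under $\P_{x,t}$ satisfies
\[
\Xi:\left(\langle X\rangle(\tau)-\langle X\rangle(\tau')\right)\le2(\tau-\tau')h(\Xi),\qquad\tau'\le\tau\le t.
\]
Almost surely this holds for all rational $\Xi$, and so for all $\Xi$. Since $\cA$ is compact and convex, all difference quotients of $\langle X\rangle$ lie in $2\cA$. This proves (B2).

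\smallskip
\emph{Proof of (B1).}
The function $\ph^\ep$ itself solves \eqref{eq:lin} with $a=a^\ep$. Hence $\ph^\ep(X(\tau),t-\tau)$ is a martingale under $\P^\ep_{x,t}$. Its quadratic variation grows at the rate
\[
2\langle a^\ep\nabla\ph^\ep,\nabla\ph^\ep\rangle=\frac{2\ep^2|\nabla\ph^\ep|^2}{|\nabla\ph^\ep|^2+\ep^2}\le2\ep^2.
\]
Therefore
\[
\E^\ep_{x,t}\left|\ph^\ep(X(\tau),t-\tau)-\ph^\ep(x,t)\right|^2\le2\ep^2\tau.
\]
Letting $\ep\to0$, we find $\ph(X(\tau),t-\tau)=\ph(x,t)$ almost surely under $\P_{x,t}$. By continuity of paths this holds for all $\tau\in[0,t]$ simultaneously. For $(x,t)\in\cM$ it is (B1).
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{th:mono}]
We use the process just constructed. Let $F\in C_b^\infty$ satisfy $[F]_{T-s_1}\le1$. Then $P^\ep_{s_1,s_2}F$ belongs to $C_b^\infty$, and $[P^\ep_{s_1,s_2}F]_{T-s_2}\le1$ by Corollary~\ref{cor:seminorm}. By (B3) and bounded convergence,
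\[
\int F\,d(\mu^{(1)}_{s_1}-\mu^{(2)}_{s_1})
=\lim_{\ep\to0}\int P^\ep_{s_1,s_2}F\,d(\mu^{(1)}_{s_2}-\mu^{(2)}_{s_2})
\le\cD_{T-s_2}(\mu^{(1)}_{s_2},\mu^{(2)}_{s_2}).
\]
Taking the supremum over $F$ completes the proof.
\end{Proof}

\section{The regular part and uniqueness}\label{sec:unique}

In the next two lemmata, $(\P_{x,t})$ is any Brownian motion along $(\Gamma_t)$. We write $Z(\tau)=(X(\tau),t-\tau)$.

\begin{Lem}\label{lem:regular}
While $Z$ stays in the regular part of $\cM$, it solves the martingale problem for $\Delta_{\Gamma_t}-D_t$. For $F$ bounded and continuous, the function $u(x,t)=\int F\,d\nu_{x,t;s}$ is smooth at regular points with $t>s$, and satisfies $D_tu=\Delta_{\Gamma_t}u$ there.
\end{Lem}

\begin{Proof}
Near a regular point, $\cM$ is the zero set of a smooth function $\rho$ whose spatial gradient on $\cM$ is a unit normal $\mathbf{n}$. By (B1), $\rho(Z)$ vanishes while $Z$ is in this neighborhood. So its quadratic variation does not grow there, which means $\langle a\mathbf{n},\mathbf{n}\rangle=0$ for almost all such times. The matrix $I-a$ is nonnegative, has trace at most $1$, and satisfies $\langle(I-a)\mathbf{n},\mathbf{n}\rangle=1$. It follows that $a=I-\mathbf{n}\otimes\mathbf{n}$.

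Let $f$ be a smooth function on space-time, and let $\vec H$ be the mean curvature vector. At regular points,
\[
\Delta_{\Gamma_t}f=(I-\mathbf{n}\otimes\mathbf{n}):\nabla^2f+\langle\vec H,\nabla f\rangle,\qquad
D_tf=\partial_tf+\langle\vec H,\nabla f\rangle.
\]
By It\^o's formula the drift of $f(Z)$ is $a:\nabla^2f-\partial_tf=(\Delta_{\Gamma_t}-D_t)f$. This is the first assertion.

By (B3) and (B4), $u(Z)$ is a continuous bounded martingale up to $\tau=t-s$. Take a small coordinate cylinder in the regular part. Let $\tilde u$ be the classical solution of the heat equation in it which agrees with $u$ on the parabolic boundary. Then $\tilde u(Z)$ is also a martingale up to the exit time, and optional stopping gives $u=\tilde u$.
\end{Proof}

\begin{Lem}\label{lem:polar}
Let $K\subset\R^m\times(0,t)$ be a Borel set with $\mathcal{H}^n_{\mathrm{par}}(K)=0$. Then $\P_{x,t}$-almost surely $Z$ does not meet $K$.
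\end{Lem}

\begin{Proof}
Consider a cylinder $B_r(z)\times(s-r^2,s+r^2)$ with $s+r^2<t$. Put
\[
w(y,s')=\sg^{-n/2}\e^{-|y-z|^2/4\sg},\qquad\sg=s'-s+2r^2.
\]
For $a\in\cA$, the bounds $\tr a\ge n$ and $a\le I$ give
\[
a:\nabla^2w\le w\left(-\frac{n}{2\sg}+\frac{|y-z|^2}{4\sg^2}\right)=\partial_{s'}w.
\]
By (B2), $w(Z)$ is a positive supermartingale as long as the time coordinate is at least $\max(s-r^2,0)$. It starts below $(t-s)^{-n/2}$, while $w\ge(3r^2)^{-n/2}\e^{-1/4}$ on the cylinder. Hence $Z$ meets the cylinder with probability at most $Cr^n(t-s)^{-n/2}$.

For $\kappa>0$, the set $K\cap\{s\le t-\kappa\}$ can be covered by small cylinders with $\sum r_i^n$ arbitrarily small. It is therefore met with probability zero. Now let $\kappa\downarrow0$.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{th:unique}]
Existence is Theorem~\ref{th:exist}. Let $(\P_{x,t})$ be any Brownian motion along $(\Gamma_t)$. By Lemma~\ref{lem:polar}, almost surely $Z(\tau)$ is regular for all $0<\tau<t$.

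Suppose first that $(x,t)$ is regular. For each $\tau<t$, the path $Z|_{[0,\tau]}$ then stays in a compact subset of the regular part. There it solves a martingale problem with smooth coefficients, by Lemma~\ref{lem:regular}. Such a problem has a unique solution up to the time of leaving all compact sets \cite[Section 10.1]{SV}. So $\P_{x,t}$ is determined.

If $(x,t)$ is singular, it is still a limit of regular points, because $Z(\tau)\to(x,t)$ as $\tau\downarrow0$. By (B4), $\nu_{x,t;s}$ is determined for $s<t$. Thus all transition kernels are determined, and (B3) determines the laws.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{th:smooth}]
Apply Theorem~\ref{th:exist} to $\Gamma_0=M_0$. Then $\Gamma_t=M_t$ for $t<T$. Let $u$ be a smooth solution of the heat equation on $(M_r)_{r\in[s,t]}$. By Lemma~\ref{lem:regular}, $u(Z)$ is a martingale. Hence the kernels of Theorem~\ref{th:exist} are the classical conjugate heat kernels, and \eqref{eq:smooth} is the case $t=t'$ of \eqref{eq:holder}.
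\end{Proof}

\begin{Proof}[Proof of Corollary~\ref{cor:entrance}]
Since $\cM$ is closed, $M_T\subset\Gamma_T$. The first assertion therefore follows from \eqref{eq:holder}, and the limit is the kernel $\nu_{x,T;s}$ of Theorem~\ref{th:exist}.

For a probability measure $\mu$ on $M_T$, the family $\mu_s=\int\nu_{x,T;s}\,\mu(dx)$ is an entrance law by (B3). By (B2) we have $W_1(\mu_s,\mu)\le\sqrt{2m(T-s)}$. So the map is injective.

Conversely, let $(\mu_s)$ be an entrance law. Again $W_1(\mu_s,\mu_t)\le\sqrt{2m|t-s|}$. Hence $\mu_t$ converges as $t\uparrow T$ to a probability measure $\mu$, which is supported in $M_T$. By \eqref{eq:holder} we may let $t\uparrow T$ in $\mu_s=\int\nu_{y,t;s}\,\mu_t(dy)$. This gives $\mu_s=\int\nu_{x,T;s}\,\mu(dx)$.
\end{Proof}

\section{Minimal hypersurfaces}\label{sec:minimal}

Let $(N,g)$ be a closed connected manifold of dimension $m=n+1$ with $\Ric\ge K$, where $K\in\R$. Let $d$ be its distance, and let $W_1$ refer to $d$.

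\begin{Thm}\label{th:minimal}
There is a constant $C_N$, depending only on $(N,g)$ and $K$, such that the heat distributions of every closed embedded minimal hypersurface $\Sigma\subset N$ satisfy
\[
W_1(p_t(x,\cdot),p_t(y,\cdot))\le C_N\,\e^{-Kt/2}\,d(x,y)^{1/2},\qquad x,y\in\Sigma,\ t\ge0.
\]
\end{Thm}

We first prove the corresponding estimate on $N$. The treatment of the curvature errors follows Hamilton \cite{Ham}.

\begin{Lem}\label{lem:manifold}
Let $a$ be a smooth admissible coefficient on $N$. Let $U$ solve \eqref{eq:lin} with $U(\cdot,0)=F\in C^\infty(N)$ and $\Lip(F)\le1$. Then
\[
|U(x,t)-U(y,t)|\le C_N\,\e^{-Kt/2}\,d(x,y)^{1/2}.
\]
\end{Lem}

\begin{Proof}
In this proof $C$ depends only on $(N,g)$ and $K$. Put $E(t)=\int|\nabla U(\cdot,t)|^2$. Proposition~\ref{prop:formula} with $\eta=1$ gives $E'\le-KE$, and so
\begin{equation}\label{eq:energy}
E(t)\le C\e^{-Kt}.
\end{equation}

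Fix $r_0\le1$ such that $2r_0$ is less than the injectivity radius. Fix a smooth nondecreasing function $\beta$ with $\beta(r)=r$ for $r\le r_0^2$ which is constant for $r\ge4r_0^2$. Given $z\in N$, $t\ge0$ and $0<r\le r_0$, put
\[
\psi=\beta(d(z,\cdot)^2),\qquad\sg=r^2+t-s,\qquad\eta=\sg^{-n/2}\e^{-\psi/4\sg},
\]
for $s\in[t_1,t]$, where $t_1=\max(t-1,0)$. Note that $0<\sg\le2$. For a unit vector $e$,
\[
\mathcal{Q}_\eta(e,e)=\eta\left(\frac{2n-\tr_{e^\perp}\nabla^2\psi}{4\sg}+\frac{|\nabla\psi|^2-4\psi}{16\sg^2}\right).
\]
On $B_{r_0}(z)$ we have $|\nabla\psi|^2=4\psi$ and $\nabla^2\psi\ge(2-C\psi)g$. Thus $\mathcal{Q}_\eta(e,e)\le C\eta\psi/\sg$ there. Outside this ball $\psi\ge r_0^2$, so $\mathcal{Q}_\eta(e,e)\le C\sg^{-2}\eta\le C$. Where $\psi/\sg\ge4n|\log\sg|$, we have
\[
\eta\psi/\sg\le C\sg^{-n/2}\e^{-\psi/8\sg}\le C.
\]
Altogether $\mathcal{Q}_\eta\le C(|\log\sg|\,\eta+1)g$.

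By Proposition~\ref{prop:formula}, the function $J(s)=\int\eta|\nabla U(\cdot,s)|^2$ satisfies
\[
J'\le C(1+|\log\sg|)J+CE.
\]
Since $\log\sg$ is integrable on $(0,2]$, Gronwall's lemma and \eqref{eq:energy} give $J(t)\le C(J(t_1)+\e^{-Kt})$. If $t\ge1$, then $\eta\le1$ at time $t_1$, so $J(t_1)\le E(t_1)$. If $t<1$, then $J(0)\le\int\eta\le C$. In both cases $J(t)\le C\e^{-Kt}$. Hence
\[
\int_{B_r(z)}|\nabla U(\cdot,t)|^2\le C\,r^{m-1}\e^{-Kt}.
\]
Morrey's lemma in normal coordinates gives the assertion when $d(x,y)$ is less than a fixed multiple of $r_0$. The general case follows by subdividing a minimizing geodesic.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{th:minimal}]
Near each point of $\Sigma$ let $\rho$ be a signed distance to $\Sigma$. As $\Sigma$ is embedded, $\rho^2$ and $\nabla\rho\otimes\nabla\rho$ are well defined and smooth in a tubular neighborhood. Let $0\le\chi\le1$ be a cutoff function supported in that neighborhood and equal to $1$ near $\Sigma$. For $0\le\ep<1$ put
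\[
a_\ep=I-(1-\ep)\,\chi\,\nabla\rho\otimes\nabla\rho.
\]
For $\ep>0$ this is a smooth admissible coefficient. Take $F\in C^\infty(N)$ with $\Lip(F)\le1$. Let $U^\ep$ solve \eqref{eq:lin} with $a=a_\ep$ and initial value $F$, and let $u$ solve the heat equation on $\Sigma$ with initial value $F|_\Sigma$. We claim that $U^\ep\to u$ on $\Sigma\times[0,T]$ for each $T$.

In the proof of the claim, $C'$ may depend on $\Sigma$, $F$ and $T$, but not on $\ep$. Let $h\in C^\infty(N)$ equal $\rho^2$ near $\Sigma$ and be positive off $\Sigma$. Near $\Sigma$ we have $a_0:\nabla^2h=2\rho\Delta\rho$, and $\Delta\rho$ vanishes on $\Sigma$ by minimality. Therefore $a_\ep:\nabla^2h\le C'(h+\ep)$ on $N$.

Let $\tilde u$ be a smooth extension of $u$ to $N\times[0,T]$ with $\tilde u(\cdot,0)=F$. By minimality, $a_0:\nabla^2\tilde u=\Delta_\Sigma u$ on $\Sigma$. So $(\partial_t-a_0:\nabla^2)\tilde u$ vanishes on $\Sigma$, and
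\[
\left|(\partial_t-a_\ep:\nabla^2)\tilde u\right|\le C'(\sqrt h+\ep)\le2C'\,\frac{h+\ep}{\sqrt\ep}.
\]
If $L$ is large, independently of $\ep$, the function $w=\e^{Lt}(h+\ep)/\sqrt\ep$ satisfies
\[
(\partial_t-a_\ep:\nabla^2)w\ge2C'\,\frac{h+\ep}{\sqrt\ep}.
\]
The maximum principle gives $|U^\ep-\tilde u|\le w$. Since $w=\e^{Lt}\sqrt\ep$ on $\Sigma$, the claim follows.

By Lemma~\ref{lem:manifold} we now have $|u(x,t)-u(y,t)|\le C_N\e^{-Kt/2}d(x,y)^{1/2}$ for $x,y\in\Sigma$. The Kantorovich--Rubinstein formula completes the proof.
\end{Proof}

Corollary~\ref{cor:sphere} is the case $N=\mathbb{S}^{n+1}$, $K=n$. If $f$ is a nonconstant eigenfunction on $\Sigma$ with eigenvalue $\lambda$, Theorem~\ref{th:minimal} bounds the oscillation of $\e^{-\lambda t}f$ by a multiple of $\e^{-Kt/2}$. Hence $\lambda\ge K/2$, which is the estimate of \cite{CW}.

The uniformity of $C_N$ also gives a compactness theorem which needs no bound on the area. It says that, in the limit, Brownian motion does not remember on which of several nearby sheets it lies.

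\begin{Cor}
Let $\Sigma_i\subset N$ be any sequence of closed embedded minimal hypersurfaces, with heat semigroups $P^i_t$. After passing to a subsequence, $\Sigma_i$ converges in the Hausdorff distance to a compact set $\Sigma_\infty$, and there is a conservative Feller semigroup $P_t$ on $\Sigma_\infty$ such that
\[
P^i_tF(x_i)\to P_tF(x)
\]
for all $F\in C(N)$, $t\ge0$ and $x_i\in\Sigma_i$ with $x_i\to x$. Its kernels satisfy the estimate of Theorem~\ref{th:minimal}.
\end{Cor}

\begin{Proof}
Pass to a subsequence converging in the Hausdorff distance. For $F\in C^\infty(N)$, minimality gives $|\Delta_{\Sigma_i}F|\le n\|\nabla^2F\|_\infty$. So $P^i_tF$ is Lipschitz in $t$, uniformly in $i$. By Theorem~\ref{th:minimal} it is also H\"older continuous in $x$, uniformly in $i$ and locally uniformly in $t$.

We apply the Arzel\`a--Ascoli theorem to a countable set of smooth functions which is dense in $C(N)$. This gives a subsequence along which the asserted convergence holds for all $F\in C(N)$. The limit is given by probability kernels supported in $\Sigma_\infty$, and these inherit the estimate of Theorem~\ref{th:minimal}. In particular $P_tF$ is continuous.

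Let $F_t\in C(N)$ be an extension of $P_tF$. Then $\sup_{\Sigma_i}|P^i_tF-F_t|\to0$. Passing to the limit in $P^i_{s+t}F=P^i_sP^i_tF$ gives the semigroup property. Strong continuity follows from $|P_tF-F|\le nt\|\nabla^2F\|_\infty$ for smooth $F$.
\end{Proof}

\end{document}
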